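# Transcendence of Weight-2 Automorphic Green's Functions and of Canonical Heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the converse of Gross–Zagier algebraicity in weight 2. Suppose that a Hecke operator does not annihilate the cusp forms on $\varGamma_0(N)$. Then, for all but finitely many CM poles, the associated Green's function takes transcendental values at every CM point off finitely many geodesics. These values are not even linear forms in logarithms of algebraic numbers, and modulo such forms they span a space of infinite dimension over $\overline{\mathbb Q}$. The same method yields transcendental Néron–Tate heights. If $P,Q$ are independent rational points on an elliptic curve over $\mathbb Q$, then at least one of $\hat h(P)$, $\hat h(Q)$, $\hat h(P+Q)$ is transcendental.

*Subject Classification (AMS 2020)*: 11J81, 11J95, 11G50, 11G18, 11F67, 14G40

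## 1. Introduction

### 1.1. Background and Motivations

For $\operatorname{Re}s>1$, the automorphic Green's function of level $N$ is

$$G_s(z,z')=-2\sum_{\gamma\in\overline\varGamma_0(N)}Q_{s-1}\left(1+\frac{|z-\gamma z'|^2}{2\operatorname{Im}z\operatorname{Im}\gamma z'}\right).$$

Let $T$ be a combination of Hecke operators that annihilates the cusp forms of even weight $k\ge4$. Gross, Kohnen and Zagier [GZ, GKZ] conjectured that the CM values of $TG_{k/2}$ are algebraic multiples of logarithms of algebraic numbers. Zhou [Zh] studied the cusp-form-free cases through Kontsevich–Zagier integrals. The conjecture is now a theorem of Li [Li] and Bruinier–Li–Yang [BLY]. Its motivic content is the subject of recent work by Brown–Fonseca [BF] and Du [Du].

These results do not say whether the hypothesis on $T$ is needed. That is a transcendence problem, and it already arises in weight 2, the case that enters the Gross–Zagier formula. There the regularized limit of $G_s$ as $s\to1$ is Néron's archimedean height pairing on $X_0(N)$ [GZ, Chap. II, §2]. Algebraicity in the unobstructed case is Abel's theorem.

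In the obstructed case one integrates a differential of the third kind with purely imaginary periods. This differential is transcendental, a fact exploited by Bruinier and Ono [BO]. Its integrals are therefore not presented as $\overline{\mathbb Q}$-linear forms in 1-periods, and the linear theory [Wü, HW] does not decide their nature. Global heights pose the same difficulty. Non-zero canonical heights are expected to be transcendental; see [Ng] for this problem of Silverman. We know of no earlier proof that some Néron–Tate height over a number field is irrational.

We treat both problems by considering several points at once. The transcendence input is Waldschmidt's algebraic subgroup theorem [Wa]. Three further ideas are borrowed.

- The study of heights by transcendence methods on toric extensions is due to Bertrand [Be]. The version of Theorem 1.2.2(a) for $e^{\hat h}$ is within reach of Ramachandra's theorem [Ra], and we do not claim it.
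- The passage to a power of the group, which absorbs algebraic coefficients, is Roy's [Ro].
- The Galois argument for CM points is in the spirit of Nekovář–Schappacher [NS] and Buium–Poonen [BP].

### 1.2. Notations and Statement of Results

We regard $\overline{\mathbb Q}$ as a subfield of $\mathbb C$ and put $\mathbb A=\overline{\mathbb Q}\cap\mathbb R$. Let $\mathcal L\subset\mathbb C$ be the $\overline{\mathbb Q}$-span of $1$ and all logarithms of non-zero algebraic numbers. If $x\notin\mathcal L$, then $x$ is transcendental, and so is $e^{\beta x}$ for every $\beta\in\overline{\mathbb Q}^\times$.

Write $X=X_0(N)$, and let $J$ be its Jacobian. Let $\langle\,,\rangle$ be Néron's symbol on divisors of degree zero with disjoint supports in $X(\mathbb C)$. It is normalized by $\langle E,\operatorname{div}f\rangle=\log|f(E)|^2$.

Take a finite sum $T=\sum\lambda_mT_m$ with $\lambda_m\in\mathbb Z$ and $\gcd(m,N)=1$. The weight-2 Green's function of Gross and Zagier is

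$$G_T(z,z')=\langle (z)-(\infty),D\rangle,\qquad D=T\big((z')-(0)\big),\quad z\notin\operatorname{supp}D.$$

A point $z\in\mathfrak H$ is *algebraic* if $j(z)\in\overline{\mathbb Q}$. A *rational geodesic* is a curve
$$c|z|^2+2a\operatorname{Re}z+b=0,\qquad a,b,c\in\mathbb Z,\quad a^2-bc>0.$$
Points and geodesics are counted modulo $\varGamma_0(N)$.

**Theorem 1.2.1** (Converse to Gross–Zagier Algebraicity in Weight 2). *Let $z'$ be algebraic, and let $\mathcal V\subset\mathbb C$ be any $\overline{\mathbb Q}$-subspace of finite dimension. Let $\mathcal E$ be the set of algebraic $z$ with $G_T(z,z')\in\mathcal L+\mathcal V$.*

(a) *If $T$ does not annihilate $\mathcal S_2(\varGamma_0(N))$, then $D$ has infinite order in $J$ for all but finitely many CM points $z'$.*

(b) *If $D$ has infinite order, then the CM points of $\mathcal E$ lie on finitely many rational geodesics. In particular, the CM values of $G_T(\cdot,z')$ span an infinite-dimensional $\overline{\mathbb Q}$-subspace of $\mathbb C/\mathcal L$.*

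(c) *If the Zariski closure of $\mathbb ZD$ in $J$ has dimension at least $3$, then all of $\mathcal E$ lies in a real algebraic subset of $X(\mathbb C)$ of dimension at most $1$.*

If $D$ has finite order, then $\exp G_T(z,z')$ is algebraic for every algebraic $z$. Thus all CM values of $G_T$ lie in $\mathcal L$ if and only if $T$ annihilates the cusp forms. The geodesics in (b) cannot be omitted (Remark 3.2.1).

**Theorem 1.2.2** (Transcendence of Canonical Heights).

(a) *Let $E$ be an elliptic curve over $\mathbb Q$, and let $P,Q\in E(\mathbb Q)$ be independent. At least one of $\hat h(P)$, $\hat h(Q)$, $\hat h(P+Q)$ lies outside $\mathcal L$.*

(b) *Every elliptic curve over $\overline{\mathbb Q}$ with rational $j$-invariant has an algebraic point of transcendental canonical height.*

(c) *Let $A$ be an abelian variety over a number field $F$, and let $\hat h$ be the canonical height of a symmetric ample line bundle. Suppose that*
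$$\operatorname{rank}A(F)>\tfrac{1+\sqrt5}{2}\,[F:\mathbb Q]\dim A.$$
*Then the points $P\in A(F)$ with $\hat h(P)\in\mathcal L$ are zeros of a non-zero rational quadratic form on $A(F)\otimes\mathbb Q$. In particular, they have density zero.*

For example, $y^2+y=x^3+x^2-2x$ has rank 2 over $\mathbb Q$. At least one of the points $(0,0)$, $(1,0)$, $(-2,0)$ has transcendental height. So does every rational point outside at most two subgroups of rank one.

The results have two limitations. We do not prove the converse in weights $k\ge4$, where the relevant intermediate Jacobians no longer supply algebraic groups. We also do not decide any one prescribed value, and Theorem 1.2.2 says nothing about a Mordell–Weil group of rank one.

### 1.3. Plan of the Proof

In §2.1 we express Néron pairings of real points by a complex linear map on the Lie algebra of a semi-abelian variety. In §2.2 we adapt Waldschmidt's theorem to values in $\mathcal L$. In §2.3 we deduce that a generic point pairs into $\mathcal L+\mathcal V$ only with a group of finite rank.

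We prove Theorem 1.2.1 in §§3.1–3.2, by combining this rank bound with the Mordell–Lang and André–Oort theorems. We prove Theorem 1.2.2 in §3.3, by a sharper count that uses the real periods. Appendix A bounds torsion over ring class fields.

## 2. Néron Pairings Modulo Logarithms

All algebraic groups in this section are commutative and defined over $\overline{\mathbb Q}$. We write $\operatorname{Lie}G$ for the complex Lie algebra. The *periods* of $G$ are the elements of $\ker\exp_G$. The set
$$\operatorname{Log}G=\exp_G^{-1}\big(G(\overline{\mathbb Q})\big)$$
is a $\mathbb Q$-vector space.

We use two published theorems. The first is the case $d_1=0$ of [Wa, Theorem 4.1]. In stating it, we use that a connected subgroup of the product of a vector group and a semi-abelian variety is itself such a product.

**Lemma 2.0.1** (Waldschmidt's Algebraic Subgroup Theorem). *Let $S$ be a semi-abelian variety, and put $\mathcal G=\mathbb G_a^r\times S$. Let $W\subseteq V\subsetneq\operatorname{Lie}\mathcal G$ be complex subspaces, with $W$ defined over $\overline{\mathbb Q}$. Let $Y\subset V\cap\operatorname{Log}\mathcal G$ be a $\mathbb Q$-subspace of finite dimension that contains $\kappa$ periods independent over $\mathbb Q$.*

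*Then there is a connected algebraic subgroup $U\times H\subset\mathcal G$ such that*
$$e:=\operatorname{codim}\big(W+\operatorname{Lie}(U\times H)\big)>0,\qquad \frac{\lambda+2\dim S/H}{e}\le\frac{2\dim S-\kappa}{\operatorname{codim}V}.$$
*Here $\lambda$ is the rank of the image of $\exp Y$ in $\mathcal G/(U\times H)$.*

**Lemma 2.0.2** (Wüstholz's Analytic Subgroup Theorem [Wü]). *Suppose that $u\in\operatorname{Log}G$ lies in a subspace $W\subset\operatorname{Lie}G$ defined over $\overline{\mathbb Q}$. Then $u\in\operatorname{Lie}H\subset W$ for some connected algebraic subgroup $H\subset G$.*

### 2.1. Néron Pairings as Linear Forms

Let $A$ be an abelian variety. A point $P\in A^\vee(\overline{\mathbb Q})$ defines an extension $G_P$ of $A$ by $\mathbb G_m$. There is a unique continuous homomorphism $\nu_P:G_P(\mathbb C)\to\mathbb R$ extending $\log|\cdot|$.

For $Q\in A(\overline{\mathbb Q})$, choose an algebraic lift $\widetilde Q$ and set
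$$[P,Q]_A=\nu_P(\widetilde Q)\bmod\mathcal L.$$
This does not depend on the lift. By the uniqueness of $\nu_P$, the pairing is bi-additive, and
$$[f^\vee P,Q]_A=[P,fQ]_B\quad\text{for }f:A\to B,\qquad[\overline P,\overline Q]_{\overline A}=[P,Q]_A.\tag{2.1.1}$$
Bars denote complex conjugation.

Néron's local symbols are given by $\nu_P$ and its $p$-adic analogues. Over $\mathbb Q_p$ the latter take values in $\mathbb Q\log p$, and the sum over all places is the Néron–Tate pairing [Bl, MT]. Up to signs fixed by convention, this gives
$$\langle E,D\rangle\equiv\pm2[D,E]_J\pmod{\mathcal L}\tag{2.1.2}$$
for algebraic divisors on $X$. For $A$, $P$ and $Q$ defined over $\mathbb Q$, it gives
$$\langle P,Q\rangle_{\rm NT}\equiv\pm[P,Q]_A\pmod{\mathcal L}.\tag{2.1.3}$$

**Lemma 2.1.1** (Linearization at Real Points). *Let $A$ have dimension $n$ and be defined over $\mathbb A$. Let $G$ be the extension of $A$ by $\mathbb T=\mathbb G_m^r$ given by $P_1,\dots,P_r\in A^\vee(\mathbb A)$. There is a $\mathbb C$-linear projection $\ell:\operatorname{Lie}G\to\operatorname{Lie}\mathbb T=\mathbb C^r$ with the following properties.*

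(a) *Its kernel contains $n$ independent periods.*

(b) *For each $Q\in A(\mathbb A)$ there is $y\in\operatorname{Log}G$ such that $\exp y$ lies over $Q$ up to torsion, and*
$$\ell(y)\equiv\big([P_i,Q]_A\big)_{i}\pmod{\mathcal L^r}.$$

*Proof.* The group $G$ is defined over $\mathbb A$. Consider $\nu=(\nu_{P_i})_i:G(\mathbb R)\to\mathbb R^r$, and let $\ell$ be the complexification of its differential.

The kernel of $\nu$ is a finite cover of $A(\mathbb R)$. Its identity component is thus a compact real torus of dimension $n$, which proves (a).

By Hilbert's Theorem 90, $Q$ lifts to $\widetilde Q\in G(\mathbb A)$. Some positive multiple $m\widetilde Q$ lies in the identity component of $G(\mathbb R)$, so it equals $\exp(my)$ with $y$ real. Then $\ell(y)=\nu(\widetilde Q)$, which proves (b). ∎

### 2.2. Absorption of Algebraic Coefficients

Let $G$ be an extension of $A$ by $\mathbb T=\mathbb G_m^r$. Let $\ell:\operatorname{Lie}G\to\operatorname{Lie}\mathbb T=\mathbb C^r$ be any $\mathbb C$-linear projection.

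Let $K\subset\mathbb C$ be a number field of degree $d$, with ring of integers $\mathcal O$. A basis of $\mathcal O$ identifies $G^d$ with $\mathcal O\otimes_{\mathbb Z}G$. Hence $\mathcal O$ acts on $G^d$, and
$$\operatorname{Lie}G^d=K\otimes_{\mathbb Q}\operatorname{Lie}G,\qquad\operatorname{Log}G^d=K\otimes_{\mathbb Q}\operatorname{Log}G.$$
The map
$$\varphi:\operatorname{Lie}G^d\to\operatorname{Lie}G,\qquad\theta\otimes y\mapsto\theta y,$$
is $K$-linear and defined over $\overline{\mathbb Q}$. We use the same letter for the corresponding maps of $A$ and $\mathbb T$.

Any finite subset of $\mathcal L^r$ lies in $\overline{\mathbb Q}^r+\varphi(\operatorname{Log}\mathbb T^d)$ once $K$ is large enough. This yields the following normalization.

> **(N)** Take finitely many $x\in K\otimes\operatorname{Log}G$ with $\ell\varphi(x)\in\mathcal L^r$. After enlarging $K$ and changing each $x$ by an element of $K\otimes\operatorname{Log}\mathbb T$, we may assume that $\ell\varphi(x)\in\overline{\mathbb Q}^r$.

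**Lemma 2.2.1** (An $\mathcal O$-Stable Obstruction). *Let $S\subset G^d$ be a connected $\mathcal O$-stable subgroup containing $\mathbb T^d$. Let $Y\subset\operatorname{Log}S$ be a $\mathbb Q$-subspace of finite dimension with $\ell\varphi(Y)\subset\overline{\mathbb Q}^r$. Suppose that $Y$ contains $\kappa$ independent periods killed by $\ell\varphi$.*

*Then there is a connected $\mathcal O$-stable subgroup $H\subset S$ such that*
$$e:=\dim\varphi(\operatorname{Lie}S)-\dim\varphi(\operatorname{Lie}H)>0,\qquad\lambda+2\dim S/H\le\frac er\,(2\dim S-\kappa).\tag{2.2.1}$$
*Here $\lambda$ is the rank of the image of $\exp Y$ in $S/H$.*

*Proof.* On $\operatorname{Lie}(\mathbb G_a^r\times S)$ define
$$\Phi(\beta,x)=\varphi(x)-\beta,$$
where $\beta$ is regarded as an element of $\operatorname{Lie}\mathbb T$. The image of $\Phi$ is $\varphi(\operatorname{Lie}S)$.

Put $W=\ker\Phi$ and $V=\ker\ell\Phi$. Then $W$ is defined over $\overline{\mathbb Q}$, and $V$ has codimension $r$. The vectors $(\ell\varphi(x),x)$ with $x\in Y$ are logarithms of algebraic points. They lie in $V$ and include $\kappa$ independent periods.

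Lemma 2.0.1 provides a subgroup $U\times H_*$. Its integer $e_*>0$ is the codimension of $\Phi(\operatorname{Lie}(U\times H_*))$ in $\varphi(\operatorname{Lie}S)$.

Let $H=\sum_{\theta\in\mathcal O}\theta H_*$. Since $\varphi$ is $K$-linear,
$$\varphi(\operatorname{Lie}H)=\varphi(\operatorname{Lie}H_*)\subset\Phi\big(\operatorname{Lie}(U\times H_*)\big).$$
So $e\ge e_*$. Passing to the further quotient $S/H$ can only decrease the left side of the inequality. ∎

### 2.3. A Rank Bound for One Extension

**Proposition 2.3.1** (Dimension Bound). *Let $\dim A=n$, and let $P\in A^\vee(\overline{\mathbb Q})$ generate a Zariski-dense subgroup. Put $G=G_P$, and let $\ell:\operatorname{Lie}G\to\operatorname{Lie}\mathbb G_m=\mathbb C$ be any projection.*

*Let $y_1,\dots,y_m$ be $\overline{\mathbb Q}$-linear combinations of elements of $\operatorname{Log}G$, with $\ell(y_j)\in\mathcal L$. If their images in $\operatorname{Lie}A$ are linearly independent over $\overline{\mathbb Q}$, then*
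$$m\le4n(n+1)^2.$$

*Proof.* By (N), there are a field $K$ and elements $x_j\in K\otimes\operatorname{Log}G$ such that
$$\varphi(x_j)\equiv y_j\pmod{\operatorname{Lie}\mathbb G_m},\qquad\ell\varphi(x_j)\in\overline{\mathbb Q}.$$
Let $Y$ be their $K$-span.

For an $\mathcal O$-stable abelian subvariety $B\subset A^d$, let $S_B$ be its preimage in $G^d$, and put $Y_B=Y\cap\operatorname{Lie}S_B$. The independence hypothesis gives $\dim_KY_{A^d}=m$ and $Y_0=0$.

We claim that every $B\ne0$ contains an $\mathcal O$-stable abelian subvariety $B'\ne B$ with
$$\dim_KY_B\le\dim_KY_{B'}+2(n+1)^2.\tag{2.3.1}$$

Apply Lemma 2.2.1 to $S_B$ and $Y_B$, with $r=1$ and $\kappa=0$. We have $e\le n+1$ and $\dim S_B\le d(n+1)$. We obtain $H\ne S_B$ with
$$\lambda+2\dim S_B/H\le2d(n+1)^2.$$
The period lattice of $S_B/H$ has rank at most $2\dim S_B/H$. Therefore
$$\dim_{\mathbb Q}Y_B/(Y_B\cap\operatorname{Lie}H)\le2d(n+1)^2.$$
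Let $B'$ be the image of $H$ in $B$. Then $Y_B\cap\operatorname{Lie}H\subset Y_{B'}$, which gives Eq. 2.3.1.

It remains to exclude $B'=B$. In that case $H$ cannot contain $\mathbb G_m^d$, because $H\ne S_B$. The torus $\mathcal O\otimes\mathbb G_m$ has no proper non-trivial $\mathcal O$-stable subtorus, so $H\to B$ is an isogeny. Thus the extension $S_B$ splits up to isogeny.

For each coordinate projection $p:B\to A$, it follows that $p^\vee P$ is torsion. By the density of $\mathbb ZP$, we get $p=0$. Hence $B=0$, a contradiction. This proves the claim.

Each step lowers $\dim_KH_1(B,\mathbb Q)$, which starts at $2n$. After at most $2n$ steps we reach $B=0$, and the bound follows. ∎

**Proposition 2.3.2** (Finite Rank of the Exceptional Group). *Let $A$ be defined over $\mathbb A$, and let $P\in A^\vee(\mathbb A)$ generate a Zariski-dense subgroup. Let $\mathcal V\subset\mathbb C$ be a $\overline{\mathbb Q}$-subspace of finite dimension. Then the group*
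$$\Gamma=\{Q\in A(\mathbb A):[P,Q]_A\in(\mathcal L+\mathcal V)/\mathcal L\}$$
*has rank at most $2n^2\big(4n(n+1)^2+\dim\mathcal V\big)$, where $n=\dim A$.*

*Proof.* For $Q\in\Gamma$, choose $y_Q$ by Lemma 2.1.1(b), and let $u_Q$ be its image in $\operatorname{Lie}A$.

The $\overline{\mathbb Q}$-span of the $y_Q$ has a subspace of codimension at most $\dim\mathcal V$ on which $\ell$ takes values in $\mathcal L$. By Proposition 2.3.1, the span of the $u_Q$ has a basis $u_{Q_1},\dots,u_{Q_m}$ with
$$m\le4n(n+1)^2+\dim\mathcal V.$$

Write $u_Q=\sum\theta_ju_{Q_j}$ with $\theta_j\in\overline{\mathbb Q}$. Lemma 2.0.2 gives an abelian subvariety $H\subset A\times A^m$ such that
$$(u_Q,u_{Q_1},\dots,u_{Q_m})\in\operatorname{Lie}H\subset\Big\{v_0=\sum\theta_jv_j\Big\}.$$
The projection $H\to A^m$ has finite kernel. By Poincaré reducibility, a non-zero multiple of $Q$ lies in $\sum_j\operatorname{End}(A)Q_j$. Finally, $\operatorname{End}(A)$ has rank at most $2n^2$. ∎

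## 3. Values of Green's Functions and Canonical Heights

We now apply §2 to the Jacobian of $X$, and then to abelian varieties over $\mathbb Q$.

### 3.1. Green's Functions at Algebraic Points

We identify $J$ with its dual. Complex conjugation acts on $X(\mathbb C)$ through $z\mapsto-\overline z$.

**Proposition 3.1.1** (Reduction to a Group of Finite Rank). *Suppose that $D$ has infinite order. There are a surjection of abelian varieties $\pi:J\times J\to A$ over $\overline{\mathbb Q}$ and a subgroup $\Gamma\subset A(\overline{\mathbb Q})$ of finite rank with the following properties. Put*
$$\psi(x,x')=\pi\big((x)-(\infty),\,(x')-(\infty)\big).$$

(a) *We have $\psi(x,\overline x)\in\Gamma$ for all $x\in\mathcal E$.*

(b) *The map $\psi$ is non-constant on every horizontal and every vertical curve of $X\times X$.*

(c) *The dimension of $A$ is at least that of the Zariski closure of $\mathbb ZD$.*

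*Proof.* Give $B=J\times J$ the real structure $(u,v)\mapsto(\overline v,\overline u)$. This makes it the Weil restriction of $J$ from $\overline{\mathbb Q}$ to $\mathbb A$.

A suitable multiple $P=m(D,\overline D)\in B^\vee(\mathbb A)$ generates a subgroup with connected Zariski closure. Call this closure $A^\vee$; it is defined over $\mathbb A$. Let $\pi:B\to A$ be dual to the inclusion. By Eq. 2.1.1,
$$2m\,[D,Q]_J=[P,(Q,\overline Q)]_B=[P,\pi(Q,\overline Q)]_A\qquad\text{for }Q\in J(\overline{\mathbb Q}).$$
The point $\pi(Q,\overline Q)$ is real. So (a) follows from Eq. 2.1.2 and Proposition 2.3.2.

The restrictions of $\pi$ to the two factors are dual to the two projections $A^\vee\to J$. The images of these projections contain $mD$ and $m\overline D$, respectively. This gives (b) and (c). ∎

*Proof of Theorem 1.2.1(c).* The variety $Z=\psi(X\times X)$ contains $0$, generates $A$, and has dimension at most $2<\dim A$. It is therefore not a translate of an abelian subvariety.

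By the Mordell–Lang theorem for groups of finite rank [Fa, Mc], $Z\cap\Gamma$ is not Zariski dense in $Z$. So the pairs $(x,\overline x)$ with $x\in\mathcal E$ lie in a proper closed subset of $X\times X$. The set of all pairs $(x,\overline x)$ is a connected real surface that is Zariski dense in $X\times X$. The resulting condition on $x$ therefore defines a real algebraic set of dimension at most $1$. ∎

### 3.2. Green's Functions at CM Points

Let $\mathcal R$ be the compositum of all ring class fields of all imaginary quadratic fields. Every CM point of $X$ is defined over $\mathcal R$. Only finitely many CM points have degree below a given bound.

We use the following uniform André–Oort theorem, which results from [Pi] and [Sc].

> For each $\delta$ there is a constant $c(\delta)$ with this property. If an irreducible plane curve of degree at most $\delta$ contains more than $c(\delta)$ pairs of singular moduli, then it is horizontal, vertical, or a modular curve $\Phi_m=0$.

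*Proof of Theorem 1.2.1(a).* The operator $T$ is non-zero on $J$. Hence the morphism $x\mapsto T((x)-(0))$ has finite fibres. It maps CM points into $J(\mathcal R)$, whose torsion subgroup is finite by Lemma A.1. ∎

*Proof of Theorem 1.2.1(b).* Take $A$, $\pi$, $\psi$ and $\Gamma$ from Proposition 3.1.1. Choose a finite Galois extension $F/\mathbb Q$ over which $A$ and $\pi$ are defined. Enlarge it so that every element of $\Gamma$ has a non-zero multiple in $A(F)$. By Lemma A.1, some integer $M\ge1$ kills the torsion of $A(F\mathcal R)$.

Let $x\in\mathcal E$ be a CM point, and put $y=\psi(x,\overline x)\in\Gamma\cap A(F\mathcal R)$. For $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/F)$, the difference $\sigma y-y$ is a torsion point of $A(F\mathcal R)$. Hence $My\in A(F)$. It follows that all $F$-conjugates of $(x,\overline x)$ lie in one fibre of $M\psi$, and that this fibre is defined over $F$.

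By Proposition 3.1.1(b), the fibres of $M\psi$ have dimension at most $1$ and contain no horizontal or vertical curve. By Bézout's theorem, their components are bounded in number and in degree, independently of $x$.

Let $C$ be a component through $(x,\overline x)$. Its stabilizer in the Galois group has bounded index. So the number of pairs of CM points on $C$ tends to infinity with the degree of $x$. For all but finitely many $x$, the image of $C$ under $(j,j)$ is therefore a modular curve $\Phi_m=0$. The integer $m$ is bounded, because the degree of $C$ is.

If $z$ represents such an $x$, then
$$-\overline z=\frac{az+b}{cz+a'}\qquad\text{for some integers with }aa'-bc=m.$$
Clearing the denominator and taking imaginary parts gives $a'=a$. Hence
$$c|z|^2+2a\operatorname{Re}z+b=0,\qquad a^2-bc=m.$$
Binary quadratic forms of bounded positive discriminant fall into finitely many $\varGamma_0(N)$-classes. Each of the finitely many remaining CM points lies on a vertical rational geodesic. This proves the first assertion.

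The CM points are dense in $X(\mathbb C)$, whereas a finite union of rational geodesics is nowhere dense. So no finite-dimensional $\mathcal V$ captures all CM values modulo $\mathcal L$. ∎

**Remark 3.2.1.** Exceptional geodesics do occur. Take $N=11$, where the Fricke involution acts on $J$ by $-1$. Let $z'$ be an algebraic point on the imaginary axis, so that $\overline D=D$. Let $z$ be any algebraic point with $11|z|^2=1$, and put $Q=(z)-(\infty)$.

Since $-\overline z=-1/(11z)$, the point $Q+\overline Q$ is torsion. Eq. 2.1.1 gives $[D,Q]_J=-[D,Q]_J$. Thus $G_T(z,z')\in\mathcal L$ at all algebraic points of this geodesic. □

### 3.3. Canonical Heights

**Proposition 3.3.1** (Néron–Tate Pairings in Large Rank). *Let $A$ be a $\mathbb Q$-simple abelian variety of dimension $n$ over $\mathbb Q$. Let*
$$M\subset A(\mathbb Q)\otimes\mathbb Q,\qquad M'\subset A^\vee(\mathbb Q)\otimes\mathbb Q$$
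*be subspaces of the same dimension $r$, stable under the endomorphisms defined over $\mathbb Q$. If $\rho:=r/n>\frac{1+\sqrt5}2$, then*
$$\langle M',M\rangle_{\rm NT}\not\subset\mathcal L.$$

*Proof.* Suppose the contrary. Let $G$ be the extension of $A$ by $\mathbb T=\mathbb G_m^r$ given by rational points that form a basis of $M'$. Take $\ell$ from Lemma 2.1.1.

By Eq. 2.1.3, a basis of $M$ gives elements $y_1,\dots,y_r\in\operatorname{Log}G$ with $\ell(y_j)\in\mathcal L^r$. Apply (N) to the $1\otimes y_j$. Let $Y$ be the $K$-span of the resulting elements and of the $n$ periods in Lemma 2.1.1(a).

Lemma 2.2.1 applies with $S=G^d$ and $\kappa=dn$. It gives an $\mathcal O$-stable subgroup $H\subset G^d$ with $e>0$ and
$$\lambda+2\dim G^d/H\le d\left(2+\frac1\rho\right)e.\tag{3.3.1}$$
We shall show that no such subgroup exists.

*Step 1: invariants of $H$.* Let $B$ be the image of $H$ in $A^d$. Let $B_0$ be the largest abelian subvariety of $B$ defined over $\mathbb Q$. Let $B_1$ be the smallest abelian subvariety of $A^d$ defined over $\mathbb Q$ that contains $B$. All three are $\mathcal O$-stable. Define $s$, $a$ and $a_1$ by
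$$ds=\dim\mathbb T^d/(H\cap\mathbb T^d),\qquad a=n-\dim\varphi(\operatorname{Lie}B),\qquad da_1=\dim A^d/B_1.$$
The rational cocharacters of $H\cap\mathbb T^d$ form a $K$-subspace of $K^r$ of codimension $s$. Hence $\varphi(\operatorname{Lie}(H\cap\mathbb T^d))$ has codimension $s$ in $\operatorname{Lie}\mathbb T$, and
$$e\le a+s.\tag{3.3.2}$$

*Step 2: dimensions.* Let $C$ be an abelian variety with an $\mathcal O$-action, and let $\sigma:K\to\mathbb C$ be an embedding. Write $m_\sigma(C)$ for the dimension of the $\sigma$-eigenspace in $\operatorname{Lie}C$. These numbers have three properties.

- They do not increase under equivariant surjections.
- They satisfy $m_\sigma(C)+m_{\overline\sigma}(C)=2\dim C/d$, because $H_1(C,\mathbb Q)$ is a $K$-vector space.
- If $C$ and the action are defined over $\mathbb Q$, then $m_\sigma(C)=\dim C/d$, because the rational Lie algebra is a $K$-vector space.

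Let $\iota$ be the given embedding of $K$. The map $\varphi$ is the projection onto the $\iota$-eigenspace, so $a=m_\iota(A^d/B)$. Applying the three properties to $A^d/B_0\to A^d/B\to A^d/B_1$, we get
$$a_1\le a,\qquad\dim A^d/B_0\ge da,\qquad2\dim A^d/B\ge d(a+a_1).\tag{3.3.3}$$

*Step 3: points.* Let $C\subset A^d$ be an abelian subvariety defined over $\mathbb Q$. It is cut out by an idempotent matrix over the division algebra $\operatorname{End}_{\mathbb Q}(A)\otimes\mathbb Q$. Such a matrix is conjugate to a coordinate projection, so
$$\dim_{\mathbb Q}\big(M^d\cap(C(\mathbb Q)\otimes\mathbb Q)\big)=\rho\dim C.\tag{3.3.4}$$
The same holds for $M'$ and $A^\vee$.

The image of $\exp Y$ in $A^d$ spans $M^d$. A rational point of $B$ lies on all Galois conjugates of $B$, so it has a non-zero multiple in $B_0$. Consequently,
$$\lambda\ge\rho\dim A^d/B_0\ge\rho\,da.\tag{3.3.5}$$

*Step 4: characters.* The characters $\chi$ of $\mathbb T^d$ that are trivial on $H\cap\mathbb T^d$ form a group of rank $ds$. Pushing out $G^d$ along $\chi$ gives an extension of $A^d$ by $\mathbb G_m$. Its class $P_\chi$ is a rational point, and $\chi\mapsto P_\chi$ embeds this group of characters in $(M')^d$.

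The image of $H$ splits the pushed-out extension over $B$. Being rational, $P_\chi$ restricts to zero on every conjugate of $B$, and hence to a torsion class on $B_1$. So a non-zero multiple of $P_\chi$ lies in $(A^d/B_1)^\vee$. By Eq. 3.3.4,
$$s\le\rho\,a_1.\tag{3.3.6}$$

*Step 5: conclusion.* We have $\dim G^d/H=ds+\dim A^d/B$. Eqs. 3.3.3, 3.3.5 and 3.3.6 give
$$\frac{\lambda+2\dim G^d/H}{d}\ge(\rho+1)a+a_1+2s\ge(\rho+1)a+\left(2+\frac1\rho\right)s.$$
Comparison with Eqs. 3.3.1 and 3.3.2 yields
$$\left(\rho-1-\frac1\rho\right)a\le0.$$
The first factor is positive by hypothesis, so $a=0$. Then $a_1=0$, $s=0$ and $e=0$, a contradiction. ∎

*Proof of Theorem 1.2.2.* (a) We have $\operatorname{End}_{\mathbb Q}(E)=\mathbb Z$. Apply Proposition 3.3.1 with $M=M'=\mathbb QP+\mathbb QQ$ and $\rho=2$. Every value of the pairing on $M$ is a rational linear combination of the three heights.

(b) By Mestre [Me], every rational number is the $j$-invariant of an elliptic curve over $\mathbb Q$ of rank at least $2$. Absolute canonical heights are preserved by isomorphisms over $\overline{\mathbb Q}$. So (a) applies.

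(c) Weil restriction reduces us to $F=\mathbb Q$, since it changes the height only by a rational factor. Rank and dimension are additive over isogeny factors. Hence some $\mathbb Q$-simple abelian subvariety $A_0$ satisfies the same rank inequality.

The polarization identifies $A_0(\mathbb Q)\otimes\mathbb Q$ with $A_0^\vee(\mathbb Q)\otimes\mathbb Q$. By Proposition 3.3.1, the quadratic map $\hat h:A(\mathbb Q)\otimes\mathbb Q\to\mathbb C/\mathcal L$ is non-zero. Composing it with a suitable $\mathbb Q$-linear functional gives the required quadratic form. ∎

## Appendix A. Torsion over Ring Class Fields

Results of this kind appear in [NS]. We include a short proof.

**Lemma A.1** (Finiteness of Torsion). *Let $F/\mathbb Q$ be a finite Galois extension, and let $A$ be a quotient of $J\times J$ over $F$. Then the torsion subgroup of $A(F\mathcal R)$ is finite.*

*Proof.* By Serre's theorem on homotheties [Wi, Théorème 3], there is an integer $h\ge1$ with this property. For all coprime positive integers $m$ and $L$, some $g\in\operatorname{Gal}(\overline{\mathbb Q}/F)$ acts on $J[L]$ as multiplication by $m^h$.

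Let $c$ be complex conjugation, and put $\gamma=cg^2c^{-1}g^2$. The element $g^2$ fixes every quadratic field. Conjugation by $c$ inverts the Galois group of each ring class field over its quadratic field. Hence $\gamma$ fixes $F\mathcal R$. On the other hand, $\gamma$ acts on $J[L]$ as multiplication by $m^{4h}$.

Let $t\in A(F\mathcal R)$ have order $q$. Lift it to a point of $(J\times J)[L]$, where $q\mid L$. Then $m^{4h}t=t$ for every $m$ prime to $L$. So the exponent of $(\mathbb Z/q\mathbb Z)^\times$ divides $4h$, and this bounds $q$. ∎
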